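# Global Strichartz estimates on asymptotically conic manifolds with arbitrary or unstable trapping

Claude

*Autonomous unpublished manuscript*

**Abstract.** On every asymptotically conic manifold of dimension $n\ge2$ we prove the Euclidean global-in-time Strichartz estimates, endpoint included, outside a compact set. There is no assumption on trapping; this answers a question of Bouclet and Mizutani. At bounded frequencies the estimates hold on the whole manifold, including in dimension two. We also prove lossless non-endpoint estimates on the whole manifold whenever local smoothing loses only a logarithm and the trapped geodesics are exponentially unstable. No curvature condition is needed, and normally hyperbolic trapping is covered.

## 1. Introduction

Let $(M,G)$ be a connected Riemannian manifold of dimension $n\ge2$ with compact, possibly empty, smooth boundary. We assume that it is asymptotically conic in the sense of [BM]. Thus, outside a compact set, $M=[R_M,\infty)\times S$ with $(S,\bar g)$ closed, and
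$$G=dr^2+r^2g(r),\qquad g-\bar g\in S^{-\nu},\quad \nu>0 .$$
The last condition means that $\partial_r^j(g-\bar g)=O(r^{-\nu-j})$ in $C^\infty(S)$ for all $j$. Every long range metric can be put in this form [BM, Appendix A]. We extend $r$ to a smooth positive function that is less than $R_M$ off the end.

Let $P=-\Delta_G$, with Dirichlet conditions. Let $\phi_t$ be the Hamiltonian flow of $H=|\xi|_G^2$, let $K\subset S^*M$ be the trapped set, and let $\pi(K)$ be its projection to $M$.

A pair $(p,q)$ is *admissible* if $2/p+n/q=n/2$ and $2\le p,q<\infty$. We write $\|\cdot\|$ for $L^2$ norms and $L^pL^q(\Omega)=L^p(\mathbb R;L^q(\Omega))$. The estimate under study is
$$\|e^{-itP}f\|_{L^pL^q(\Omega)}\le C\|f\|.\tag{$S_\Omega$}$$
We say that $f$ has *frequency* $\lambda$ if $f=1_{[\lambda/2,2\lambda]}(\sqrt P)f$.

### Previous results

Bouclet and Mizutani [BM] proved the following.

1. If $n\ge3$, then $(S_M)$ holds for data of bounded frequency.
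2. For large $R$, $(S_{\{r>R\}})$ holds for high frequency data, provided the trapping is *temperate*:
$$\|\chi(P-\tau\pm i0)^{-1}\chi\|\le C_\chi\tau^N\qquad(\tau\ge1,\ \chi\in C_c^\infty(M)).\tag{1.1}$$
In general this norm can be exponentially large. They ask whether the estimate then persists or fails.
3. If $n\ge3$ and $\partial M=\emptyset$, then $(S_M)$ holds when $K=\emptyset$. It also holds for $p>2$ under the hypotheses of Burq, Guillarmou and Hassell [BGH]: negative curvature on a convex neighbourhood of $\pi(K)$, and topological pressure $\mathcal P(1/2)<0$.

The nontrapping case for scattering metrics with $n\ge3$ is due to Hassell and Zhang [HZ]; see [ZZ] for potentials. Without a trapping hypothesis, exterior estimates were known locally in time [Mi], and for Euclidean ends with a local norm of the solution on the right side [MMT]. For low frequencies in dimension two and Euclidean ends, see [MMT] and the discussion in [Di].

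More recently, Huang, Sogge, Tao and Zhang [HSTZ] removed the pressure condition on negatively curved asymptotically hyperbolic surfaces. Z. Zhang [Z] deduced lossless estimates on the unit time interval for asymptotically conic surfaces with negatively curved core.

### New results

**Theorem A.** *Let $M$ be any asymptotically conic manifold of dimension $n\ge2$. There is $R=R(M)$ such that, for every admissible pair:*

*(a) $(S_{\{r>R\}})$ holds for all $f\in L^2(M)$;*

*(b) for each $\lambda_1>0$, $(S_M)$ holds for all $f=1_{[0,\lambda_1]}(\sqrt P)f$.*

For estimates on all of $M$ we assume $\partial M=\emptyset$ and consider three conditions. Fix $\beta\in C_c^\infty((0,\infty);[0,1])$ equal to $1$ on $[1/4,4]$, and put $U(t)=e^{-ithP}$.

**(LS)** For each $\chi\in C_c^\infty(M)$ and all $f$ of frequency $\lambda\gg1$, we have $\|\chi e^{-itP}f\|_{L^2L^2}^2\le C_\chi\lambda^{-1}\log\lambda\,\|f\|^2$.

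**(U)** For each compact $\mathcal K\subset T^*M\setminus0$ there are $c,\mu>0$ such that $\|d\phi_t(\zeta)\|\ge ce^{\mu t}$ whenever $t\ge0$ and $\zeta,\phi_t\zeta\in\mathcal K$.

**(D)** For some $c>0$ and some real $\chi\in C_c^\infty(M)$ with no zero on $\pi(K)$, we have $\|\chi U(t)\beta^2(h^2P)\chi\|_{L^1\to L^\infty}\lesssim|ht|^{-n/2}$ for $|t|\le c\log(1/h)$ and small $h$.

**Theorem B.** *Let $n\ge2$ and $\partial M=\emptyset$, and assume (LS).*

*(i) If (U) holds, then $(S_M)$ holds for all admissible pairs with $p>2$.*

*(ii) If (D) holds, then $(S_M)$ holds for all admissible pairs.*

We call $K$ *normally hyperbolic* if the following holds. The cone over $K$ is a symplectic submanifold of $T^*M$. Over $K$ there is a continuous invariant splitting $T(S^*M)=TK\oplus E^+\oplus E^-$, with $E^\pm$ of equal positive rank. For some $T>0$,
$$\|d\phi_{\pm T}v\|\ge2\max(1,\|d\phi_{\pm T}|_{TK}\|)\,\|v\|\qquad(v\in E^\pm).$$

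**Corollary C.** *Let $n\ge2$ and $\partial M=\emptyset$. Then $(S_M)$ holds for all admissible pairs with $p>2$ in each of these cases:*

1. *$K$ is hyperbolic and $\mathcal P(1/2)<0$;*
2. *$K$ is normally hyperbolic;*
3. *$M$ is a surface as in [Z, Theorem 1].*

*If $K=\emptyset$, or if $M$ satisfies (A1)–(A4) of [BGH], then $(S_M)$ holds for all admissible pairs.*

Theorem A removes hypothesis (1.1) and the restriction $n\ge3$ from [BM]. Case 1 removes the curvature and convexity hypotheses of [BGH] and [BM], and allows conjugate points. Case 3 makes the theorem of [Z] global in time. The last assertion gives the endpoint that [BGH] and [BM] exclude.

Case 2 includes the Riemannian Schwarzschild manifold $(\mathbb R^3\setminus0,(1+m/2|x|)^4dx^2)$, whose trapped geodesics are the great circles of the minimal sphere. I know of no earlier lossless result for general normally hyperbolic trapping. The endpoint under (LS) and (U) alone is not proved here.

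Passing from local smoothing to Strichartz estimates goes back to [ST], and balancing a logarithmic loss against logarithmic times is the idea of [BGH]. Section 7 adapts the bilinear approach to refined Strichartz inequalities [TVV, BV] and the selection of a time scale from [JKV]. Lee's bilinear theorem is also used, differently, in [HSTZ].

## 2. Preliminaries

We use the following known results. Two more are stated in Sections 7 and 9.

**(T1)** [BM, Theorem 1.3]. Suppose that an asymptotically conic manifold with $n\ge2$, possibly with boundary, satisfies (1.1). Let $f_0\in C_c^\infty(\mathbb R)$ equal $1$ on $[-1,1]$. Then for some $R$ and all admissible pairs, $\|(1-f_0)(P)e^{-itP}f\|_{L^pL^q(r>R)}\lesssim\|f\|$.

**(T2)** [IS]. The operator $P$ has no positive eigenvalue, and the limiting absorption principle holds on $(0,\infty)$. Consequently, by Kato's theory [RS, §XIII.7], a bound $\|1_\Omega(P-\tau\pm i0)^{-1}1_\Omega\|\le C_1$ for $\tau\in I\subset(0,\infty)$ and bounded $\Omega$ implies $\|e^{-itP}1_I(P)f\|_{L^2L^2(\Omega)}^2\lesssim C_1\|f\|^2$.

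**(T3)** Cardoso and Vodev [CV, Theorem 1.1]. With no assumption on trapping, there is $R_0$ such that, for $\Omega=\{R_0<r<R\}$ and $\lambda\gg1$,
$$\|1_\Omega(P-\lambda^2\pm i0)^{-1}1_\Omega\|\le C_R\lambda^{-1}.$$
Their hypotheses are convexity of the end and bounds $|q|\le C$, $\partial_rq\le Cr^{-1-\delta}$ on an effective potential. Here convexity holds for large $r$, as in (3.1) below, and $q\in S^{-2}$. By (T2), for $f$ of frequency $\lambda\gg1$,
$$\|e^{-itP}f\|_{L^2L^2(R_0<r<R)}\le C_R\lambda^{-1/2}\|f\|.\tag{2.1}$$

**(T4)** [BGT, §2]. On a closed manifold, for $\psi\in C_c^\infty(\mathbb R)$ and small $|t|$, the operator $U(t)\psi(h^2P)$ has a WKB parametrix, and its $L^1\to L^\infty$ norm is $O(|ht|^{-n/2})$. Hence $\|e^{-itP}\psi(h^2P)f\|_{L^p([0,h];L^q)}\lesssim\|f\|$ for admissible pairs. The construction is local, and it is uniform over $C^\infty$-bounded, uniformly elliptic families of metrics.

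Put $\mathcal L=P-i\partial_t$ and $\hat w(\tau)=\int e^{it\tau}w(t)\,dt$. We say that $w$ has *time frequency* $\lambda$ if $\hat w$ is supported in $[\lambda^2/4,4\lambda^2]$. This property is preserved by spatial cutoffs. For such $w$, Bernstein's inequality in $t$ gives
$$\|w\|_{L^pL^q}\lesssim\lambda^{1-2/p}\|w\|_{L^2L^q}.\tag{2.2}$$
If $\chi$ is a cutoff with $|\nabla\chi|\lesssim\lambda$, the identity $\|\nabla(\chi w)\|^2=\operatorname{Re}\langle Pw,\chi^2w\rangle+\|w\nabla\chi\|^2$ gives
$$\|\nabla(\chi w)\|_{L^2L^2}\lesssim\lambda\|w\|_{L^2L^2(\operatorname{supp}\chi)}+\lambda^{-1}\|\chi\mathcal Lw\|_{L^2L^2}.\tag{2.3}$$

**Reduction to one frequency.** Let $u_\lambda=e^{-itP}1_{[\lambda,2\lambda)}(\sqrt P)f$ for $\lambda\in2^{\mathbb Z}$. Apply the Littlewood–Paley inequality in $t$ for $L^q$-valued functions [HNVW, Chapter 5]. Since $L^pL^q$ has type 2, finite sums satisfy
$$\Big\|\sum u_\lambda\Big\|_{L^pL^q(\Omega)}^2\lesssim\sum\|u_\lambda\|_{L^pL^q(\Omega)}^2 .$$
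Zero is not an eigenvalue of $P$. By Fatou's lemma, it therefore suffices to prove each estimate for data of frequency $\lambda$, uniformly in $\lambda$.

**Lemma 2.1.** *Let $\Omega'\Subset\Omega$ be open and relatively compact in the interior of $M$. If $w$ has time frequency $\lambda\ge1$, then*
$$\|w\|_{L^pL^q(\Omega')}\lesssim\lambda^{1/2}\|w\|_{L^2L^2(\Omega)}+\lambda^{-1/2}\|\mathcal Lw\|_{L^2L^2(\Omega)},$$
*uniformly over families of metrics as in (T4).*

*Proof.* By (2.3) we may cut off $w$ and work on a closed manifold. Write $w=w_1+w_2$, where $w_1=\psi(P/\lambda^2)w$ and $\psi=1$ on $[0,8]$.

On an interval $I$ of length $1/\lambda$, use (T4) and Duhamel's formula, starting from a time at which $\|w_1(t)\|^2$ is at most its mean. This gives
$$\|w_1\|_{L^p(I;L^q)}\lesssim\lambda^{1/2}\|w\|_{L^2(I;L^2)}+\lambda^{-1/2}\|\mathcal Lw\|_{L^2(I;L^2)}.$$
These bounds sum over $I$ because $p\ge2$.

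The spectral theorem gives $\|Pw_2\|_{L^2L^2}\lesssim\|\mathcal Lw\|_{L^2L^2}$. The embedding $H^{2/p}\subset L^q$ and (2.2) then give $\|w_2\|_{L^pL^q}\lesssim\lambda^{-1}\|\mathcal Lw\|_{L^2L^2}$. ∎

## 3. Model ends

Let $\mathcal F$ be the closure in $S^{-\nu/2}$ of the compactly supported families $\gamma(r)$, $r\ge1$, of symmetric 2-tensors on $S$. It is a Fréchet space containing $S^{-\nu}$. For small $\gamma\in\mathcal F$, let $X_\gamma=[1,\infty)\times S$ with metric $dr^2+r^2(\bar g+\gamma)$ and Dirichlet Laplacian $P_\gamma$.

Write the volume form as $J\,dr\,d\mathrm{vol}_{\bar g}$. Then
$$J^{1/2}P_\gamma J^{-1/2}=-\partial_r^2+L(r)+V,\qquad \langle L(r)w,w\rangle=r^{-2}\int_S|d_Sw|_{\bar g+\gamma}^2\,d\mathrm{vol}_{\bar g},$$
with $V\in S^{-2}$ real. Primes will denote $r$-derivatives. Fix an open neighbourhood $\mathcal U$ of $0$ in $\mathcal F$ on which
$$\tfrac12\bar g\le\bar g+\gamma\le2\bar g,\qquad -L'\ge\tfrac3{2r}L,\qquad |V|\le Cr^{-2}.\tag{3.1}$$
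Put $D=J^{-1/2}\partial_rJ^{1/2}$, and let $\nabla_S$ be the angular part of the gradient.

The next lemma is a radiation estimate, proved with the multiplier of Ikebe and Saitō.

**Lemma 3.1.** *There is $\lambda_0\ge1$ with the following property, uniformly in $\gamma\in\mathcal U$. Let $\operatorname{Im}k>0$ and $\kappa=|\operatorname{Re}k|\ge\lambda_0$. Let $w=(P_\gamma-k^2)^{-1}F$ with $F$ compactly supported, and put $e=(D-ik)w$. Then for $\rho\ge1$,*
$$\|e\|+\|\nabla_Sw\|+\kappa\rho^{-1/2}\|w\|_{L^2(r<\rho)}\lesssim\|rF\|.\tag{3.2}$$
*If $F$ is supported in $\{r\le\rho\}$, then also*
$$\kappa\|w\|_{L^2(r<\rho)}\lesssim\rho\|F\|.\tag{3.3}$$

*Proof.* We may assume $\operatorname{Re}k>0$ and $F$ smooth. Then $w$ is smooth and decays exponentially. Conjugate by $J^{1/2}$, write $|\cdot|$ for the norm of $L^2(S)$, and put $\ell=\langle Lw,w\rangle$.

The equation reads $e'=(L+V)w-F-ike$. Therefore
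$$(|e|^2-\ell)'=-\langle L'w,w\rangle+2\operatorname{Im}k\,(|e|^2+\ell)+2\operatorname{Re}\langle Vw-F,e\rangle .$$
By (3.1),
$$\big(r(|e|^2-\ell)\big)'\ge|e|^2+\tfrac12\ell-2r|Vw-F|\,|e|.$$
The left side has integral $-|e(1)|^2\le0$. Hence
$$\|e\|+\|\nabla_Sw\|\lesssim\|w/r\|+\|rF\|.\tag{3.4}$$

Green's formula and $\operatorname{Im}k^2>0$ give $\operatorname{Im}\langle w',w\rangle(r)\le\|Fw\|_{L^1}$. The left side equals $\kappa|w|^2+\operatorname{Im}\langle e,w\rangle$. Thus
$$\kappa^2|w(r)|^2\le|e(r)|^2+2\kappa\|Fw\|_{L^1}.\tag{3.5}$$
Integrate this against $r^{-2}dr$ and use $\|Fw\|_{L^1}\le\|rF\|\|w/r\|$. We get $\kappa\|w/r\|\lesssim\|e\|+\|rF\|$. For large $\kappa$, this and (3.4) give
$$\|e\|+\|\nabla_Sw\|+\kappa\|w/r\|\lesssim\|rF\|.$$

Finally, integrate (3.5) over $[1,\rho]$. The bound $\kappa\|Fw\|_{L^1}\lesssim\|rF\|^2$ gives (3.2). The bound $\|Fw\|_{L^1}\le\|F\|\|w\|_{L^2(r<\rho)}$ gives (3.3). ∎

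The same Green formula shows that (3.5) also holds on the end of $M$, for the resolvent of $M$.

For small $\epsilon$, the region $\{\epsilon r\ge1\}$ of $(M,\epsilon^2G)$ is $X_{\gamma_\epsilon}$, where $\gamma_\epsilon(r)=g(r/\epsilon)-\bar g$. We have $\gamma_\epsilon\to0$ in $\mathcal F$ as $\epsilon\to0$. We need (T1) uniformly in $\epsilon$, and we obtain this from its statement alone.

**Lemma 3.2.** *Fix an admissible pair. There are $R_*>1$, $\epsilon_0>0$ and $\gamma_*$ supported in $\{r<R_*\}$ with the following property. For $\epsilon\le\epsilon_0$, the family $\gamma=\gamma_*+\gamma_\epsilon$ lies in $\mathcal U$, and $v=e^{-itP_\gamma}f$ satisfies*
$$\|v\|_{L^pL^q(r>R_*)}+\sup_{\rho\ge1}(\lambda/\rho)^{1/2}\|v\|_{L^2L^2(r<\rho)}\lesssim\|f\|\tag{3.6}$$
*for $f$ of frequency $\lambda\ge4\lambda_0$, uniformly in $\epsilon$.*

*Proof.* The second term is controlled by (3.3) and (T2).

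Take $f_0$ as in (T1), supported in $[-4,4]$. Identify all the spaces $L^2(X_\gamma)$ by conjugation with $(J/r^{n-1})^{1/2}$, a factor bounded above and below. Let $E_N$ be the set of $\gamma\in\mathcal U$ such that
$$\|(1-f_0)(P_\gamma/\lambda_0^2)e^{-itP_\gamma}f\|_{L^pL^q(r>N)}\le N\|f\|\quad\text{for all }f.$$

By (3.3), each component of $X_\gamma$, with its metric multiplied by $\lambda_0^2$, satisfies (1.1). So (T1) gives $\mathcal U=\bigcup_NE_N$.

If $\gamma_j\to\gamma$, the quadratic forms converge in norm on their common domain. Bounded continuous functions of $P_{\gamma_j}$ therefore converge strongly. By Fatou's lemma, $E_N$ is closed in $\mathcal U$.

By Baire's theorem some $E_N$ has an interior point $\gamma_*$, which by density we may take compactly supported. Then $\gamma_*+\gamma_\epsilon\in E_N$ for small $\epsilon$. Take $R_*\ge N$ beyond the support of $\gamma_*$. ∎

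## 4. One shell controls the whole end

The Christ–Kiselev lemma is unavailable at $p=2$. We replace it by the radiation estimate.

**Proposition 4.1.** *Fix an admissible pair. There is $A$ such that the following holds uniformly in $\lambda>0$ and $R\ge A\max(1,1/\lambda)$. If $f$ has frequency $\lambda$ and $u=e^{-itP}f$, then*
$$\|u\|_{L^pL^q(r>16R)}+\sup_{\rho\ge R}(\lambda/\rho)^{1/2}\|u\|_{L^2L^2(R<r<\rho)}\lesssim\mathcal N,$$
*where $\mathcal N=\|f\|+(\lambda/R)^{1/2}\|u\|_{L^2L^2(R<r<4R)}$.*

*Proof.* The inequality is scale invariant. Rescale with $\epsilon=R_*/R$. For large $A$ we may then assume that $R=R_*$, that $\lambda\ge4\lambda_0$, and that $M$ coincides on $\{r\ge R_*\}$ with a model $X_\gamma$ from Lemma 3.2. These models form a bounded family.

*Step 1: retarded and advanced solutions.* Let $\chi(r)$ vanish for $r\le2R_*$ and equal $1$ for $r\ge3R_*$. On $X_\gamma$ we have $\mathcal L(\chi u)=F:=[P,\chi]u$. The function $F$ has time frequency $\lambda$. By (2.3),
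$$m:=\|F\|_{L^2L^2}\lesssim\lambda^{1/2}\mathcal N .$$

For $\eta>0$ put
$$w_\pm^\eta(t)=\pm i\int_{\pm(t-s)>0}e^{-i(t-s)P_\gamma-\eta|t-s|}F(s)\,ds,$$
so that $\hat w_\pm^\eta=(P_\gamma-\tau\mp i\eta)^{-1}\hat F$. Apply (3.2) and Plancherel's theorem. The energy identity then also gives
$$\sup_t\|w_\pm^\eta(t)\|^2\le2\|Fw_\pm^\eta\|_{L^1L^1}\lesssim m^2/\lambda.$$

Let $w_\pm$ be weak-$*$ limits along a sequence $\eta\to0$. They have time frequency $\lambda$ and solve $\mathcal Lw_\pm=F$. Let $\Theta$ be the Fourier multiplier $\sqrt\tau$, and put $e_\pm=(D\mp i\Theta)w_\pm$. Then for all $\rho\ge1$,
$$\|e_\pm\|_{L^2L^2}+\|\nabla_Sw_\pm\|_{L^2L^2}+\lambda\rho^{-1/2}\|w_\pm\|_{L^2L^2(r<\rho)}\lesssim m.\tag{4.1}$$

The functions $v_\pm=\chi u-w_\pm$ solve the homogeneous equation on $X_\gamma$ and have $L^\infty L^2$ norm $O(\mathcal N)$. Their data have frequency $\lambda$, so (3.6) applies to them. With (4.1), this proves the $L^2L^2$ assertion. It remains to bound $w_+$ in $L^pL^q(r>16R_*)$.

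*Step 2: an identity.* Put $v=w_+-w_-=v_--v_+$. By the definition of $e_\pm$,
$$2i\Theta w_+=(D+i\Theta)v-e_++e_-.\tag{4.2}$$
At time frequency $\lambda$, the operator $\Theta^{-1}$ is convolution in $t$ with a kernel of $L^1$ norm $O(1/\lambda)$.

Interior $L^q$ elliptic estimates on balls of radius comparable to $1/\lambda$ give
$$\|Dv\|_{L^q(r>2R_*)}\lesssim\lambda\|v\|_{L^q(r>R_*)}+\lambda^{-1}\|P_\gamma v\|_{L^q(r>R_*)}.$$
Applying (3.6) to $v$, $\Theta v$ and $P_\gamma v$, we get $\|(D+i\Theta)v\|_{L^pL^q(r>2R_*)}\lesssim\lambda\mathcal N$.

*Step 3: the radiation terms.* Let $\rho\ge16R_*$ and $\Omega_\rho=\{\rho/2<r<4\rho\}$. Lemma 2.1, rescaled by $\rho$, gives
$$\|e_\pm\|_{L^pL^q(\rho<r<2\rho)}\lesssim(\lambda/\rho)^{1/2}m+(\rho/\lambda)^{1/2}\|\mathcal Le_\pm\|_{L^2L^2(\Omega_\rho)}.\tag{4.3}$$
On $\Omega_\rho$ we have $F=0$, so
$$\mathcal Le_\pm=[P,D]w_\pm=-J^{-1/2}(L'+V')J^{1/2}w_\pm .$$
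This is $\rho^{-3}$ times a second order operator on $S$ with bounded coefficients, applied to $w_\pm$.

Let $n_j$ be the norm of $w_\pm$ on $\mathbb R\times\Omega_\rho$ obtained by replacing $L^2(S)$ with $H^j(S,\bar g)$. By (4.1), $n_1\lesssim\rho m$. By (4.1) and interior regularity for $(P-\tau)\hat w_\pm=0$, we have $n_3\lesssim(\lambda\rho)^3\rho^{1/2}\lambda^{-1}m$. Hence
$$n_2\lesssim(n_1n_3)^{1/2}\lesssim\lambda\rho^{9/4}m.$$
So (4.3) is $O(\lambda^{1/2}\rho^{-1/4}m)$. Summing over dyadic $\rho$ gives $\|e_\pm\|_{L^pL^q(r>16R_*)}\lesssim\lambda\mathcal N$. Now use (4.2). ∎

## 5. Proof of Theorem A

We first record two inequalities valid for all $n\ge2$. For $r\ge R_1\gg1$ we have $\Delta r\ge1/(2r)$. For a compactly supported Lipschitz function $\varphi\ge0$, the divergence theorem gives
$$\int_{r>R_1}\frac{\varphi}{2r}+\int_{r=R_1}\varphi\le\int|\nabla\varphi|.$$
Poincaré's inequality on the connected set $\{r\le R_1\}$ then gives $\int_M\varphi/r\lesssim\int_M|\nabla\varphi|$.

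Take a finite partition of unity with gradients $O(1/r)$, subordinate to sets that are bi-Lipschitz to Euclidean domains. It follows that $\|\varphi\|_{L^{n/(n-1)}}\lesssim\|\nabla\varphi\|_{L^1}$. Applying these two bounds to powers of $|v|$ gives, for $v\in H_0^1(M)$ and admissible $(p,q)$,
$$\int\frac{|v|^2}{r}\lesssim\|v\|\|\nabla v\|,\qquad\|v\|_{L^q}\lesssim\|v\|^{1-2/p}\|\nabla v\|^{2/p}.\tag{5.1}$$
Both inequalities are scale invariant.

**Lemma 5.1.** *Fix $\lambda_1,B>0$. If $0<\operatorname{Im}k\le\operatorname{Re}k=\lambda\le\lambda_1$, then*
$$\|1_{\{r<B/\lambda\}}(P-k^2)^{-1}1_{\{r<B/\lambda\}}\|\lesssim\lambda^{-2}.$$

*Proof.* Fix $\kappa\ge\lambda_0$ so large that $\gamma_\epsilon\in\mathcal U$ for all $\epsilon\le\lambda_1/\kappa$. Rescale with $\epsilon=\lambda/\kappa$.

If the lemma fails, there are $B'\ge4$ and solutions of $(P-k_j^2)w_j=F_j$ on $(M,\epsilon_j^2G)$ such that, with $r$ now the rescaled radius,
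$$\operatorname{Re}k_j=\kappa,\quad\operatorname{supp}F_j\subset\{r\le B'\},\quad\|F_j\|\to0,\quad\|w_j\|_{L^2(r<B')}=1 .$$
Since $\|w_j\|\le\|F_j\|/\operatorname{Im}k_j^2$, we have $k_j\to\kappa$. The equation bounds $\nabla w_j$ in $L^2(r<3)$.

Apply (3.2) to $\chi w_j$, where $\chi$ vanishes near $\{r\le1\}$ and equals $1$ for $r\ge2$. This bounds $(D-ik_j)w_j$ in $L^2(r>2)$. By (3.5) on the rescaled manifold,
$$\kappa^2\|w_j\|_{L^2(2<r<\rho)}^2\le C+2\kappa\rho\|F_j\|\qquad\text{for all }\rho .$$
Thus every local limit of $w_j$ is square integrable. Pass to a subsequence with $\epsilon_j\to\epsilon$.

If $\epsilon>0$, local compactness produces a nonzero eigenfunction with positive eigenvalue. This contradicts (T2).

If $\epsilon=0$, a subsequence converges in $L^2_{\rm loc}$ on the exact cone $(0,\infty)\times S$ to an $L^2$ solution of $-\Delta w=\kappa^2w$. Each angular mode of $w$ is $r^{1-n/2}$ times a solution of Bessel's equation in $\kappa r$. Such a function is square integrable at infinity only if it vanishes. Hence $w_j\to0$ in $L^2(\delta<r<B')$ for every $\delta>0$.

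The first inequality in (5.1), applied to a cutoff of $w_j$, gives $\|w_j\|_{L^2(r<\delta)}^2\le C\delta$. This contradicts the normalization. ∎

*Proof of Theorem A(b).* Let $f$ have frequency $\lambda\le\lambda_1$. Lemma 5.1 and (T2) give, for every $B$,
$$\lambda\|u\|_{L^2L^2(r<B/\lambda)}\le C_B\|f\|.$$
For large $B$, Proposition 4.1 with $R=B/\lambda$ bounds $u$ in $L^pL^q(r>16R)$.

Let $\chi$ equal $1$ on $\{r\le16R\}$ and vanish for $r\ge32R$, with $|\nabla\chi|\lesssim\lambda$. By (2.2), (5.1) and (2.3),
$$\|\chi u\|_{L^pL^q}\lesssim\lambda^{1-2/p}\lambda^{2/p}\|u\|_{L^2L^2(r<32R)}\lesssim\|f\|.\qquad∎$$

*Proof of Theorem A(a).* By (b) we may assume $\lambda\gg1$. Take $R=\max(A,R_0)$. By (2.1), $\mathcal N\lesssim\|f\|$, so Proposition 4.1 gives the estimate on $\{r>16R\}$. Lemma 2.1 and (2.1) give it on $\{2R_0<r<17R\}$. Hence it holds on $\{r>2R_0\}$, a set independent of $(p,q)$. ∎

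The same argument gives, for $\lambda\gg1$ and uniformly in $\rho$,
$$\|e^{-itP}f\|_{L^2L^2(R_0<r<\rho)}^2\lesssim\rho\lambda^{-1}\|f\|^2.\tag{5.2}$$

## 6. From logarithmic times to all times

From now on $\partial M=\emptyset$ and $h$ is small. Then $M$ has bounded geometry. Fix a uniform semiclassical quantization $\operatorname{Op}$ that is self-adjoint on real symbols.

For symbols supported in $\{H\le C\}$, the standard calculus [Zw] gives
$$\operatorname{Op}(a)\operatorname{Op}(b)=\operatorname{Op}(ab)+O(h),\qquad \tfrac ih[\operatorname{Op}(a),\operatorname{Op}(b)]=\operatorname{Op}(\{a,b\})+O(h).$$
The second formula also holds for commutators with $h^2P$. The errors are in operator norm and are controlled by finitely many derivatives of the symbols. Each derivative of $\phi_t$ is $O(e^{C|t|})$ on $\{H\le C\}$. Differentiating $U(-s)\operatorname{Op}(a\circ\phi_{t-s})U(s)$ in $s$ therefore gives
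$$U(-t)\operatorname{Op}(a)U(t)=\operatorname{Op}(a\circ\phi_t)+O(he^{C|t|}).\tag{6.1}$$
This remains true if the derivatives of $a$ are themselves $O(e^{C|t|})$.

**Proposition 6.1.** *Assume (LS), and let $(p,q)$ be admissible. Suppose that $\chi\in C_c^\infty(M)$ has no zero on $\pi(K)$ and that, for some $c>0$,*
$$\|\chi U(t)\beta(h^2P)g\|_{L^p([0,c\log(1/h)];L^q)}\lesssim h^{-1/p}\|g\|.\tag{6.2}$$
*Then $(S_M)$ holds.*

*Proof.* We start with a finite speed estimate. For $\chi'\in C_c^\infty(M)$ there is $B$ such that, for $T\ge1$ and $|t|\le T$,
$$\|\chi'U(t)\beta(h^2P)1_{\{r>BT\}}g\|_{L^2\cap L^q}\lesssim h\|r^{-2}g\|.\tag{6.3}$$
To see this, write $P^jU(t)\beta(h^2P)=\int m(s)\cos(s\sqrt P)\,ds$. Nonstationary phase gives $m(s)=O((h/|s|)^N)$ for $|s|\ge CT$ and every $N$. By finite propagation speed, only $|s|\ge\rho/2$ contributes for data supported in $\{r>\rho\}$. Summing over dyadic shells and using local elliptic regularity gives (6.3).

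Let $f$ have frequency $1/h$ and norm $1$. By (LS) and (5.2),
$$\int_{\mathbb R}\|U(s)f\|_{L^2(r<\rho)}^2\,ds\lesssim\log(1/h)+\rho.\tag{6.4}$$

*Near $\pi(K)$.* Put $T=c\log(1/h)$ and $y(s)=\|(1+r/T)^{-2}U(s)f\|\le1$. By (6.4), $\int y^2\lesssim T$. Apply (6.2) to $1_{\{r\le BT\}}U(s)f$, and (6.3) to the rest. We obtain
$$\|\chi U(t)f\|_{L^p([s,s+T];L^q)}\lesssim h^{-1/p}y(s).$$
Raise this to the power $p$ and integrate in $s$. Since $y^p\le y^2$,
$$T\,\|\chi U(t)f\|_{L^pL^q}^p\lesssim h^{-1}T.$$
After rescaling time, this is the required estimate near $\pi(K)$.

*Away from $\pi(K)$.* Let $\chi'\in C_c^\infty(M\setminus\pi(K))$. Every geodesic through $\operatorname{supp}\chi'$ reaches $\{r>R_0\}$ in some time direction. By compactness there is a finite decomposition
$$\chi'\beta(H)=\sum_ia_i\cdot(\chi_e\beta(H))\circ\phi_{t_i},$$
with $a_i\in C_c^\infty(T^*M)$ and $\chi_e\in C_c^\infty(\{r>R_0\})$. By (6.1), the operator
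$$E=\chi'\beta(h^2P)-\sum_i\operatorname{Op}(a_i)U(-t_i)\chi_eU(t_i)\beta(h^2P)$$
has norm $O(h)$. By (6.3), in fact $\|Eg\|\lesssim h\|r^{-2}g\|$. Hence
$$\|\chi'U(s)f\|\lesssim\sum_i\|\chi_eU(s+t_i)f\|+h\|r^{-2}U(s)f\|.$$
By (2.1) and (6.4), the right side is bounded in $L^2(ds)$. Lemma 2.1 now gives the Strichartz estimate on compact subsets of $M\setminus\pi(K)$.

Theorem A covers the exterior region and the bounded frequencies. ∎

By the Keel–Tao theorem [KT], (D) implies (6.2) for every admissible pair. **This proves Theorem B(ii).** For part (i), we show that (U) implies (6.2) for every $\chi$ and every $p>2$.

## 7. A refined Strichartz inequality

In this section we fix the admissible pair
$$p=\frac{2(n+3)}n,\qquad q=\frac{2(n+3)}{n+1}.$$
Note that $2<q<\min(p,4)$. We use the following case of Lee's bilinear theorem.

**(T5)** [L, Theorem 1.1]. Let $B$ range over a compact set of positive definite matrices. On a fixed compact subset of $\mathbb R\times\mathbb R^n\times\mathbb R^n$, let $\Phi(s,z,\eta)$ be a sufficiently small $C^\infty$ perturbation of $z\cdot\eta-sB\eta\cdot\eta$. Let $T_jg=\int e^{i\Lambda\Phi}a_j(s,z,\eta)g(\eta)\,d\eta$, where $a_1,a_2$ are bounded in $C_c^\infty$ and have $\eta$-supports at distance at least $1/2$. Then for $\Lambda\ge1$ and $\varepsilon>0$,
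$$\|T_1g_1\,T_2g_2\|_{L^{q/2}}\le C_\varepsilon\Lambda^{-2(n+1)/q+\varepsilon}\|g_1\|\|g_2\|.$$
The constant is uniform under such perturbations. This is the form in which the theorem is applied after parabolic rescaling in [L].

By a partition of unity we may assume that $\chi$ is supported in a convex coordinate patch $\Omega$. Extend the metric from $\Omega$ to $\mathbb R^n$. Choose a real $\chi_1\in C_c^\infty(\Omega)$ equal to $1$ near $\operatorname{supp}\chi$. For a small fixed $t_0$, put
$$\mathcal Tf(t)=\chi U(t)\beta(h^2P)f,\qquad0\le t\le t_0 .$$

The parametrix in (T4) gives $\mathcal Tf=T(\chi_1f)+O_{L^\infty L^q}(h\|f\|)$, where
$$Tg(t,x)=(2\pi h)^{-n}\iint e^{i(\Psi(t,x,\xi)-x'\cdot\xi)/h}a_h(t,x,\xi)g(x')\,dx'd\xi .$$
The phase is smooth, with $\Psi=x\cdot\xi-tH(x,\xi)+O(t^2)$. The amplitude is bounded in $C_c^\infty$, and its $\xi$-support lies in the interior of a compact annulus $\mathcal A\not\ni0$. At each fixed time, $T$ is bounded on $L^2$.

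Fix a grid of cubes of small side $\theta_*$. Call a grid cube a *top cube* if its double meets the $\xi$-support of the amplitude. We take $\theta_*$ so small that these doubles lie in $\mathcal A$. Fix a real smooth $\psi$ supported in $[-0.55,0.55]^n$ whose integer translates sum to $1$.

A *packet* of width $\delta\in[h,h^{1/2}]$ centred at $(x_0,\xi_0)$ is a function
$$\varphi(x)=\frac{\chi_1(x)}{\sqrt{\det G(x)}}\,\delta^{-n/2}e^{i(x-x_0)\cdot\xi_0/h}\,\check\psi\Big(\frac{x-x_0}\delta\Big),$$
where $x_0\in\mathbb R^n$ and $\xi_0+(h/\delta)\operatorname{supp}\psi\subset\mathcal A$. Packets have bounded $L^2$ norms.

**Proposition 7.1.** *There is $\alpha>0$ such that, for $\|f\|\le1$,*
$$h^{1/p}\|\mathcal Tf\|_{L^pL^q}\lesssim(h+m)^\alpha,\qquad m=\sup_{0\le s\le t_0}\ \sup_{\varphi\text{ packet}}|\langle U(s)f,\varphi\rangle|.$$

*Proof. Step 1: selecting a time scale.* Let $F(t)=h^{1/p}\|\mathcal Tf(t)\|_{L^q}$. Duality and the dispersive estimate give, for every $a\ge0$,
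$$\Big(\int aF\Big)^2\lesssim\iint a(t)a(s)|t-s|^{-2/p}\,dt\,ds.\tag{7.1}$$
By the Hardy–Littlewood–Sobolev inequality in Lorentz spaces, $\|F\|_{L^{p,2}}\lesssim1$. Hence $\|F\|_{L^p}\lesssim\varepsilon^{1-2/p}$, where $\varepsilon=\|F\|_{L^{p,\infty}}\lesssim1$.

Choose a set $E$ on which $F\ge\frac12\varepsilon|E|^{-1/p}$. By (7.1) with $a=1_E$, there is $t_1$ such that
$$\int_E|t_1-s|^{-2/p}ds\gtrsim\varepsilon^2|E|^{1-2/p}.$$
Let $I=\{s\in[0,t_0]:|s-t_1|\le C\varepsilon^{-p}|E|\}$. For large $C$, at most half of this integral comes from outside $I$. The part from $I$ is $O(|E\cap I|^{1-2/p})$. So $|E\cap I|\gtrsim\varepsilon^C|E|$, and therefore
$$\|F\|_{L^q(I)}\gtrsim\varepsilon^C|I|^{1/q-1/p}.$$

Put $\sigma=|I|$, $g=\chi_1U(\inf I)f$ and $\mathcal M=\sigma^{1/q}(h\sigma)^{-1/p}$. In the rest of the proof, space-time norms are taken over $[0,\sigma]\times\mathbb R^n$. It suffices to prove that, for all $A\ge1$,
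$$\|Tg\|_{L^q}\lesssim\mathcal M\big(A^{-c}+A^Cm^{1-2/q}\big).\tag{7.2}$$
Indeed, this gives $\varepsilon^C\lesssim A^{-c}+A^Cm^{1-2/q}+h$, and we optimize in $A$.

*Step 2: kernel bounds.* Fix $\xi_1\in\mathcal A$ and $\theta\le\theta_*$. Put $\Lambda=\sigma\theta^2/h$ and $y=\partial_\xi\Psi(t,x,\xi_1)$. The map $x\mapsto y$ is a diffeomorphism close to the identity. For $|\eta|\le C$, Taylor's formula gives
$$\Psi(t,x,\xi_1+\theta\eta)=\Psi(t,x,\xi_1)+\theta y\cdot\eta-t\theta^2\big(G^{-1}(x)+tR\big)\eta\cdot\eta,\tag{7.3}$$
where the matrix $R$ is bounded in $C^\infty$.

Insert into $T$ a smooth compactly supported cutoff in $\eta$. The resulting kernel is $O((\theta/h)^n)$. Integration by parts in $\eta$ improves this to
$$O\big((\theta/h)^n(\theta|y-x'|/h)^{-N}\big)\qquad\text{for }|y-x'|\ge C\sigma\theta.\tag{7.4}$$

*Step 3: a bilinear gain.* Let $Q,Q'$ be cubes of side $\theta$ at distance between $\theta$ and $C\theta$, with $Q$ centred at $\xi_1$. Let $g_1,g_2$ have semiclassical Fourier supports in $\frac{11}{10}Q$ and $\frac{11}{10}Q'$. We claim that, if $\Lambda\ge1$,
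$$\|Tg_1\,Tg_2\|_{L^{q/2}}\lesssim\mathcal M^2\Lambda^{-1/(2n+6)}\|g_1\|\|g_2\|.\tag{7.5}$$

Insert cutoffs to $\frac65Q$ and $\frac65Q'$ into the two amplitudes. Divide space-time into tubes $\{y\in B\}$, where $B$ runs over a grid of cubes of side $\sigma\theta$ with centres $y_B$. On the tube over $B$, replace $g_j$ by $1_{CB}g_j$.

By (7.4) and Young's inequality, the total error in $Tg_j$ has $L^q$ norm $O(\Lambda^{-N}\mathcal M\|g_j\|)$ for every $N$. Here we used $\sigma^{1/q}(\theta/h)^{2/p}=\Lambda^{1/p}\mathcal M$. The kernel bounds also give $\|Tg_j\|_{L^q}\lesssim\Lambda^C\mathcal M\|g_j\|$. So the errors are acceptable in (7.5).

On one tube, set $t=\sigma s$ and $y=y_B+\sigma\theta z$. By (7.3), up to terms depending only on $(s,z)$ or only on $\eta$, we have $\Psi/h=\Lambda\Phi$ with
$$\Phi=z\cdot\eta-sG^{-1}(y_B)\eta\cdot\eta+O_{C^\infty}(t_0).$$
For small $t_0$, (T5) applies. It bounds the $L^{q/2}$ norm of the product on this tube by $\|1_{CB}g_1\|\|1_{CB}g_2\|$ times
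$$C(\theta/h)^n\big(\sigma(\sigma\theta)^n\big)^{2/q}\Lambda^{-2(n+1)/q+\varepsilon'}=C\mathcal M^2\Lambda^{-1/(n+3)+\varepsilon'}.$$
Take $\varepsilon'=1/(2n+6)$ and sum over $B$ by Cauchy–Schwarz. This proves (7.5).

*Step 4: summation.* Let $\theta_0$ be the smallest number $2^{-j}\theta_*$, $j\ge0$, that is at least $A(h/\sigma)^{1/2}$. If there is none, let $\theta_0=\theta_*$. Then $h^{1/2}\le\theta_0\le2A(h/\sigma)^{1/2}$.

For dyadic subcubes $Q$ of side $\theta_0$ and centre $\xi_Q$, put $g_Q=\psi((hD_x-\xi_Q)/\theta_0)g$ and $u_Q=Tg_Q$. It suffices to estimate $u=\sum u_Q$, summed over the subcubes of one top cube. Write $Q\sim Q'$ if the closures meet.

Each pair $Q\not\sim Q'$ has a unique pair of ancestors of the same size that do not touch but whose parents do. Such pairs exist only if $\theta_0<\theta_*$, and then $\Lambda\ge4^jA^2$ at side $2^j\theta_0$. Apply (7.5) and Cauchy–Schwarz at each scale. For any signs $\epsilon_Q,\epsilon_Q'$ we get
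$$\Big\|\sum_{Q\not\sim Q'}\epsilon_Q\epsilon'_{Q'}u_Qu_{Q'}\Big\|_{L^{q/2}}\lesssim\mathcal M^2A^{-2c}.$$
By Khintchine's inequality for double sums, $(\sum_{Q\not\sim Q'}|u_Qu_{Q'}|^2)^{1/2}$ obeys the same bound.

Each cube touches boundedly many others, and $q\le4$. Expanding $u^2$, and then $(\sum|u_Q|^2)^2$, gives the pointwise inequality
$$|u|^2\lesssim\Big|\sum_{Q\not\sim Q'}u_Qu_{Q'}\Big|+\Big(\sum_{Q\not\sim Q'}|u_Qu_{Q'}|^2\Big)^{1/2}+\Big(\sum_Q|u_Q|^q\Big)^{2/q}.$$

It remains to treat the last term. Each value $g_Q(x_0)$ is $(\theta_0/h)^{n/2}$ times the inner product of $U(\inf I)f$ with a packet of width $h/\theta_0$. Step 2 therefore gives $\|u_Q\|_{L^\infty}\lesssim A^C(h\sigma)^{-n/4}m$. Also $\sum_Q\|u_Q\|_{L^2}^2\lesssim\sigma$. Since $n(q-2)/4=q/p$,
$$\sum_Q\|u_Q\|_{L^q}^q\lesssim\mathcal M^q(A^Cm)^{q-2}.$$
This proves (7.2). ∎

## 8. Packets do not refocus

We need a quantitative form of the Putnam–Kato positive commutator argument.

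**Lemma 8.1.** *Let $Y,Z$ be bounded self-adjoint operators, and put $W=\frac ih[Y,Z]$. Let $d>0$ and $\kappa\in\mathbb R\setminus0$. If $\|v\|,\|v'\|\lesssim1$ and $\|Zv'\|\lesssim d$, then*
$$|\kappa|\,|\langle v,v'\rangle|^2\lesssim\frac dh\|Yv\|+\|(W-\kappa)v\|+\frac1d\|[Z,W]\|.$$

*Proof.* Duhamel's formula gives
$$[Y,e^{isZ}]=hse^{isZ}W+O(hs^2\|[Z,W]\|).$$
Insert this into $\arctan(Z/d)=\frac1{2i}\int e^{-d|s|}(e^{isZ}-1)\,ds/s$. We obtain
$$\frac{id}h[Y,\arctan(Z/d)]=(1+Z^2/d^2)^{-1}W+O(d^{-1}\|[Z,W]\|).$$
The expectation of the left side in $v$ is $O(d\|Yv\|/h)$. This bounds $|\kappa|\langle(1+Z^2/d^2)^{-1}v,v\rangle$ by the right side of the lemma. Finally,
$$|\langle v,v'\rangle|^2\le\langle(1+Z^2/d^2)^{-1}v,v\rangle\,\big(\|v'\|^2+d^{-2}\|Zv'\|^2\big).\qquad∎$$

**Proposition 8.2.** *Assume (U). There are $\mu,C>0$ such that, for all packets $\varphi,\varphi'$ and all $t\in\mathbb R$,*
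$$|\langle U(t)\varphi,\varphi'\rangle|^2\lesssim e^{-\mu|t|/2}+e^{C|t|}h^{1/4}.$$

*Proof.* By symmetry we may assume $t\ge1$. Let the packets have widths $\delta,\delta'$ and centres $\zeta=(x_0,\xi_0)$, $\zeta'=(x_0',\xi_0')$.

Fix an open set $\Omega_1$ with $\operatorname{supp}\chi_1\subset\Omega_1\Subset\Omega$. A packet centred outside $\Omega_1$ has norm $O(h^\infty)$, so we may assume $x_0,x_0'\in\Omega_1$. Choose a real $b\in C_c^\infty(T^*\Omega\setminus0)$ equal to $1$ near $\overline{\Omega_1}\times\mathcal A$. Choose a real $\tilde b\in C_c^\infty(T^*\Omega)$ equal to $1$ near
$$\{x\in\pi(\operatorname{supp}b),\ H\le\max\nolimits_{\operatorname{supp}b}H\}.$$
Let $\mu$ be given by (U) for $\mathcal K=\operatorname{supp}b$.

A packet satisfies $\operatorname{Op}(b)\varphi=\varphi+O(h)$, $\|(x-x_0)\varphi\|\lesssim\delta$ and $\|(hD_x-\xi_0)\varphi\|\lesssim h/\delta$. Since $h\le\delta\le h/\delta$, Taylor's formula for $a$ gives
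$$\|(\operatorname{Op}(a)-a(\zeta))\varphi\|\lesssim h/\delta,\tag{8.1}$$
$$\|\operatorname{Op}(a)\varphi\|\lesssim\delta\quad\text{if }a=0\text{ on }T^*_{x_0}M.\tag{8.2}$$
The constants are bounded by a $C^N$ norm of $a$. Put $v=U(t)\varphi$.

*Case 1: $\delta\delta'\le he^{-\mu t/2}$.* Here we use dispersion along the geodesic, which conjugate points cannot undo.

Let $\Sigma=\phi_t(T^*_{x_0}M)$, $y_0=\tilde b\,(x-x_0)\cdot\xi$ and $y=y_0\circ\phi_{-t}$. Then $y=0$ on $\Sigma$. Along $T^*_{x_0}M$, where $\tilde b=1$, the Hamilton field of $y_0$ is $-\xi\cdot\partial_\xi$. By homogeneity, $\pi\phi_t(x_0,s\xi)=\pi\phi_{st}(x_0,\xi)$. It follows that
$$\{y,x_j\}=-t\,\partial_{\xi_j}H\quad\text{on }\Sigma\cap\operatorname{supp}b.\tag{8.3}$$

Write $b=\sum_{j=1}^nb_j$, with $\operatorname{supp}b_j\subset\operatorname{supp}b$ and $\partial_{\xi_j}H\ne0$ on $\operatorname{supp}b_j$. Choose real $c_j\in C_c^\infty$ equal to $-1/\partial_{\xi_j}H$ near $\operatorname{supp}b_j$. Put $z_j=\tilde b\,(x-x_0')_j$. We apply Lemma 8.1 to the vectors $v_j=\operatorname{Op}(b_j)v$ and $\varphi'$, with
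$$Y=\operatorname{Op}(c_jy),\quad Z=\operatorname{Op}(z_j),\quad\kappa=t,\quad d=\max(\delta',h^{3/4}).$$
The required bounds are as follows.

- By (8.2), $\|Z\varphi'\|\lesssim d$.
- By (6.1), $Yv_j=\operatorname{Op}(c_jb_j)U(t)\operatorname{Op}(y_0)\varphi+O(he^{Ct})$. Hence $\|Yv_j\|\lesssim\delta+he^{Ct}$.
- By (8.3), the symbol $(\{c_jy,z_j\}-t)b_j$ vanishes on $\Sigma$. So (6.1) and (8.2) give $\|(W-t)v_j\|\lesssim e^{Ct}\delta$.
- By the calculus, $\|[Z,W]\|\lesssim he^{Ct}$.

Summing over $j$, we obtain
$$|\langle v,\varphi'\rangle|^2\lesssim\frac{d\delta}h+e^{Ct}\Big(d+\delta+\frac hd\Big)\lesssim\frac{\delta\delta'}h+e^{Ct}h^{1/4}.$$
This proves the proposition in Case 1.

*Case 2: $\delta\delta'>he^{-\mu t/2}$.* Now $h/\delta$ and $h/\delta'$ are at most $h^{1/2}e^{\mu t/2}$.

If $\phi_t\zeta\notin\operatorname{supp}b$, then (6.1) and (8.1) give $\|\operatorname{Op}(b)v\|\lesssim e^{Ct}h^{1/2}$, which suffices.

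Otherwise let $z_1,\dots,z_{2n}$ be the coordinates $(x,\xi)$ multiplied by $\tilde b$. Up to sign, the numbers $\{z_i\circ\phi_{-t},z_j\}(\phi_t\zeta)$ are the entries of $d\phi_t(\zeta)$. By (U), one of them, call it $\kappa$, satisfies $|\kappa|\gtrsim e^{\mu t}$. Apply Lemma 8.1 to $v$ and $\varphi'$, with
$$Y=\operatorname{Op}(z_i\circ\phi_{-t})-z_i(\zeta),\quad Z=\operatorname{Op}(z_j)-z_j(\zeta'),\quad d=h/\delta'.$$
By (6.1) and (8.1), $\|Z\varphi'\|\lesssim d$ and
$$\|Yv\|\lesssim h/\delta+he^{Ct},\qquad\|(W-\kappa)v\|\lesssim e^{Ct}h/\delta,\qquad\|[Z,W]\|\lesssim he^{Ct}.$$
Therefore
$$|\langle v,\varphi'\rangle|^2\lesssim e^{-\mu t}\frac h{\delta\delta'}+e^{Ct}h^{1/2}\le e^{-\mu t/2}+e^{Ct}h^{1/2}.\qquad∎$$

*Proof of Theorem B(i).* First take $(p,q)$ as in Section 7. Let $\|F\|_{L^{p'}L^{q'}}=1$ and $f=h^{1/p}U(t)\mathcal T^*F$. By (T4), $\|f\|\lesssim1$. For any packet $\varphi$,
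$$|\langle U(s)f,\varphi\rangle|\le h^{1/p}\|\mathcal TU(-t-s)\varphi\|_{L^pL^q}.$$
Bound the right side by Propositions 7.1 and 8.2. Then apply Proposition 7.1 to $f$. For some $c,c'>0$ we obtain
$$h^{2/p}\|\mathcal TU(t)\mathcal T^*\|_{L^{p'}L^{q'}\to L^pL^q}\lesssim e^{-c'|t|}\qquad\text{for }|t|\le c\log(1/h).\tag{8.4}$$

By (T4) and unitarity, the left side is $O(1)$ for every admissible pair. By interpolation, (8.4) holds for every admissible pair with $p>2$, with $c'$ depending on $p$.

Cut $[0,c\log(1/h)]$ into intervals of length $t_0$. The $TT^*$ operator associated with (6.2) has blocks $\mathcal TU((j-k)t_0)\mathcal T^*$. By (8.4) and Young's inequality from $\ell^{p'}$ to $\ell^p$, its norm is $O(h^{-2/p})$. This proves (6.2), and Proposition 6.1 completes the proof. ∎

## 9. Proof of Corollary C

Fix $R\ge R_0$ so large that $-\partial_rH\ge(H-\xi_r^2)/r$ for $r\ge R$, where $\xi_r$ is the radial momentum. Then $r$ is convex along geodesics in $\{r\ge R\}$, and $\pi(K)\subset\{r<R\}$.

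**Condition (U).** By convexity, unit speed orbit segments with endpoints in a fixed compact set stay in a fixed compact set. Given an open neighbourhood of $K$, they lie in it except for initial and final pieces of bounded length. Otherwise a limit would give a trapped point outside that neighbourhood.

In cases 1–3 the unstable bundle over $K$ is expanded and dominates an invariant complement. In case 3 this follows from negative curvature near $\pi(K)$. Hence, for some $T$, the map $d\phi_T$ sends a narrow cone field about the unstable bundle strictly into itself, and expands its vectors by a factor greater than $3/2$. Both properties persist on a neighbourhood of $K$. Iteration and homogeneity give (U).

**Condition (LS).** In case 3 it is proved in [Z, §2.2], from a spectral gap theorem of Z. Tao.

In the other cases, embed $\{r\le9R\}$ isometrically in a closed manifold $N$. Let $\omega\in C^\infty(N;[0,1])$ vanish exactly on $\{r\le6R\}$, behave like $e^{-1/(r-6R)}$ at its edge, and equal $1$ outside $\{r\le7R\}$. Put $Q=h^2P_N-1$. We use the following result of Nonnenmacher and Zworski.

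**(T6)** If $K$ is empty, hyperbolic with $\mathcal P(1/2)<0$, or normally hyperbolic, then
$$\|(Q\pm i\omega^2)^{-1}\|\lesssim h^{-1}\log(1/h).$$

The hyperbolic case is [NZ1, Proposition 9.2], in the form used in [Da] and [DV1, §5]. The normally hyperbolic case is [NZ2, Theorem 2]. The geometry of the region $\{\omega=1\}$ is immaterial, because the operator is elliptic there.

We deduce (LS) by the square root gain of [DV2], which we prove directly. Let $w=(Q+i\omega^2)^{-1}v$. Then $\|\omega w\|^2\le\|v\|\|w\|$.

Choose $0\le\vartheta\in C_c^\infty((R,9R))$ with $\vartheta'\ge0$ for $r\le7R$ and $\vartheta,\vartheta'>0$ on $[2R,5R]$. Put $a=\vartheta(r)\xi_r\beta(H)$ and $A=\operatorname{Op}(a)$. Let $\chi_2\in C_c^\infty((2R,5R))$ equal $1$ on $[3R,4R]$. Since $\{H,a\}=\beta(H)(2\vartheta'\xi_r^2-\vartheta\partial_rH)$, we have
$$\{H,a\}+C\omega^2+C(1-\beta(H))^2\ge c\chi_2^2 .$$
The sharp Gårding inequality gives
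$$\|\chi_2w\|^2\lesssim h^{-1}|\operatorname{Im}\langle Qw,Aw\rangle|+\|\omega w\|^2+\|Qw\|^2+h\|w\|^2.$$
Insert $Qw=v-i\omega^2w$, and use $\omega^2A+A\omega^2=2\omega A\omega+O(h^2)$. By (T6),
$$\|\chi_2w\|^2\lesssim h^{-1}\|v\|\|w\|+\|v\|^2+h\|w\|^2\lesssim h^{-2}\log(1/h)\|v\|^2.$$

Suppose now that $v$ is supported in $\{r\le4R\}$ and $Qv$ is supported in $\{3R\le r\le4R\}$. Then $\|v\|^2=\langle Qv,w\rangle=\langle Qv,\chi_2w\rangle$, so
$$\|v\|\lesssim h^{-1}\sqrt{\log(1/h)}\,\|Qv\|.\tag{9.1}$$

Let $u=e^{-itP}f$ with $f$ of frequency $\lambda\gg1$. Let $\chi$ equal $1$ on $\{r\le3R\}$ and vanish for $r\ge4R$. By (T2), $\chi u\in L^2L^2$. Apply (9.1) to $v=\chi\hat u(\tau)$ with $h=\tau^{-1/2}$. Plancherel's theorem, (2.3) and (2.1) give
$$\|\chi u\|_{L^2L^2}\lesssim\frac{\sqrt{\log\lambda}}\lambda\|[P,\chi]u\|_{L^2L^2}\lesssim\Big(\frac{\log\lambda}\lambda\Big)^{1/2}\|f\|.$$
Together with (2.1), this is (LS). Theorem B(i) now gives cases 1–3.

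**The endpoint.** If $K=\emptyset$, then (D) holds with $\chi=0$. Under (A1)–(A4), condition (D) is the logarithmically extended dispersive estimate of [BGH, §3]. In both cases (LS) was just verified, so Theorem B(ii) applies. ∎
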